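# Superpatterns for 213-Avoiding Permutations Have Length $n\cdot 2^{\Theta(\sqrt{\log n})}$

Claude

*Autonomous unpublished manuscript*

## Abstract

A superpattern for a class of permutations is a permutation containing every member of length $n$ as a pattern. Bannister, Cheng, Devanny and Eppstein showed that superpatterns for the 213-avoiding permutations give universal point sets for planar graphs. They placed the optimal length between $\Omega(n\log n)$ and $n^2/4+\Theta(n)$.

We prove that the optimal length is $n\cdot 2^{\Theta(\sqrt{\log n})}$. The upper bound is $O(n\log n\cdot 2^{\sqrt{2\log n}})$, and it carries over to universal point sets. It uses the size-dependent rounding that Gawrychowski, Janczewski and Łopuszański developed for routing in trees. The lower bound holds for arbitrary superpatterns, so this approach cannot give universal point sets of size $n\log^{O(1)}n$.

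## 1 Introduction

Many problems ask for one small object that contains every member of a large family. Labeling schemes are one instance, since the set of all labels must accommodate every input at once. This paper transfers a technique from labeling schemes to permutations and determines how far it can go there.

**Superpatterns.** A permutation *contains* $\pi$ if it has a subsequence in the same relative order as $\pi$, and otherwise it *avoids* $\pi$. Containing all permutations of length $n$ takes length $\Theta(n^2)$ [4]. Bannister et al. [5] initiated the study of superpatterns for restricted classes. Their central quantity, which we denote by $\mathrm{sp}(n)$, is the minimum length of a permutation containing every 213-avoiding permutation of length $n$. Table 1 summarizes the bounds.

| Class | Lower bound | Upper bound |
|---|---|---|
| Avoiding 213 and 132 [2, 5] | $\Omega(n\log n)$ | $O(n\log n)$ |
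| Proper subclasses of the 213-avoiding class [5] | $n$ (trivial) | $n\log^{O(1)}n$ |
| Avoiding 213 [5] | $\Omega(n\log n)$ | $n^2/4+\Theta(n)$ |
| **Avoiding 213, this paper** | $n\cdot2^{\Omega(\sqrt{\log n})}$ | $O(n\log n\cdot2^{\sqrt{2\log n}})$ |

*Table 1: Lengths of superpatterns.*

**Universal point sets.** A point set is *$n$-universal* if every $n$-vertex planar graph has a crossing-free straight-line drawing with its vertices in the set. Grid drawings give sets of size $O(n^2)$ [8, 13], and at least $(1.293-o(1))n$ points are needed [12]. Bannister et al. proved that $\mathrm{sp}(n)+3$ points suffice. Their bound for proper subclasses left open the possibility that $\mathrm{sp}(n)$ is also $n\log^{O(1)}n$.

**Interval-based schemes in trees.** The 213-avoiding permutations encode ordered forests, which can be represented by nested intervals. Rounding such intervals is the basis of ancestry labels of length $\log n+O(\sqrt{\log n})$ [1] and $\log n+O(\log\log n)$ [6, 7].

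Gawrychowski, Janczewski and Łopuszański [9] extended the method to routing, with a second-order term $O((\log\log n)^2)$ that is now known to be optimal [11]. They round small subtrees coarsely, which can happen only a few times on any root-to-leaf path. They also let the precision grow with the weight of a node, and pay for it by forcing trailing zeroes into its position, a device from [3]. Their scheme is free to reorder children. A superpattern does not have this freedom.

**Our results.** We show that $\mathrm{sp}(n)=O(n\log n\cdot 2^{\sqrt{2\log n}})$ (Theorem 6) and $\mathrm{sp}(n)\ge n\cdot2^{\Omega(\sqrt{\log n})}$ (Theorem 10). This determines $\log(\mathrm{sp}(n)/n)$ up to a constant factor.

We claim no priority for the qualitative statement $\mathrm{sp}(n)=n^{1+o(1)}$ or its consequence for point sets, as recent preprints may contain it. The contribution is the exact order of the exponent, in particular the lower bound, together with the explicit upper bound.

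**Overview of the methods.** Section 3 divides the subtree sizes into levels, as in [1]. Within a level, each non-branching path is drawn as concentric intervals with a rounded centre. This doubles the space once per level. In Section 4 we apply the idea of [9]. The radii on level $j$ are given $j$ trailing zeroes, and the saved bits are spent on more precise centres, so that higher levels can be wider.

Section 6 shows that a constant-factor loss per level is unavoidable. A path with subtrees hanging to its left and right forces the superpattern to follow a staircase. We choose a staircase that bends slightly, in a random direction, at many scales. If a sparse point set could follow it with little waste, then the directions at some scale could be compressed. The staircase is the snowflake curve familiar from the analyst's travelling salesman problem [10], and we use a standard square-function inequality from that area.

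## 2 Preliminaries

Logarithms are binary. We identify a permutation with a set of points in the plane having distinct coordinates. A *copy* of a pattern is a subset with the same horizontal and vertical orders.

All forests are rooted and ordered. We write $|T|$ for the number of nodes of $T$, and $T_v$ for the subtree rooted at $v$. For two distinct nodes, either one is an ancestor of the other or one is to the left of the other.

The *pattern* of a forest has one point per node. Its $x$-coordinate is the position in preorder. Its $y$-coordinate is the position in the mirrored preorder, which visits roots and children from right to left. Thus an ancestor is smaller than its descendant in both coordinates. If $u$ is to the left of $v$, then $u$ has the smaller $x$ and the larger $y$. The following fact is standard.

**Fact 1.** *The patterns of forests are exactly the 213-avoiding permutations.*

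*Proof.* An occurrence of 213 would consist of two incomparable nodes with a common descendant, which is impossible. Conversely, in a 213-avoiding permutation the entries larger than the first entry precede those smaller than it. Make the first entry a root. Recursively turn the larger entries into the forest of its children, and the smaller entries into the remaining trees. ∎

**Definition 2.** A *representation* of a forest assigns a closed real interval $[l_v,r_v]$ to every node $v$, such that:

- $l_u<l_v\le r_v<r_u$ whenever $u$ is a proper ancestor of $v$;
- $r_u<l_v$ whenever $u$ is to the left of $v$.

**Fact 3.** *If every $n$-node forest has a representation by intervals from a family $\mathcal I$, then $\mathrm{sp}(n)\le|\mathcal I|$.*

*Proof.* Map $[l,r]$ to the point $(l,-r)$. Every representation becomes a copy of the pattern of its forest, with all inequalities strict. A small perturbation makes all coordinates distinct and preserves these copies. ∎

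## 3 Framework for superpatterns

We first describe a family of intervals with adjustable parameters, and then try the simplest choice of them.

### 3.1 Concentric intervals

Fix $h\ge1$ and thresholds $1=m_0<m_1<\dots<m_h$ with $m_h\ge n$. Put
$$\varepsilon=1/h,\qquad c_j=2^{j+1}(1+\varepsilon)^j,\qquad N=c_hn.$$
For $1\le j\le h$, let $g_j=\varepsilon c_{j-1}m_{j-1}/2$ and choose a unit $u_j$ with $0<u_j\le c_{j-1}$.

The family $\mathcal I_0$ consists of the intervals $[i,i]$ for integers $i\in(0,N)$. For $j\ge1$, the family $\mathcal I_j$ consists of the intervals $[z-\rho,z+\rho]$ such that:

- the centre $z\in(0,N)$ is a multiple of $g_j$;
- the radius $\rho\in(0,c_jm_j/2]$ is a multiple of $u_j$.

Since $c_j\le4c_{j-1}$,
$$|\mathcal I_j|\le\frac N{g_j}\cdot\frac{c_jm_j}{2u_j}\le 4hN\cdot\frac{m_j}{m_{j-1}u_j}.\tag{1}$$

**Lemma 4.** *Let $T$ be a tree with $|T|\le m_j$, and let $J\subseteq(0,N)$ be an open interval of length at least $c_j|T|$. Then $T$ has a representation inside $J$ by intervals from $\mathcal I_0\cup\dots\cup\mathcal I_j$.*

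*Proof.* We use induction on $j$. For $j=0$, the interval $J$ has length at least 2 and contains an integer.

Let $j\ge1$, and write $c=c_{j-1}$, $g=g_j$ and $u=u_j$. Call a node $v$ *big* if $|T_v|>m_{j-1}$, and *small* otherwise. By induction, any sequence of subtrees with small roots and $x$ nodes in total fits into an open interval of length $cx$. We may therefore assume that the root is big.

Partition the big nodes into *chains* by joining a node to its big child whenever it has exactly one. Each chain ends at a node with no big child or with at least two. There are at most $|T|/m_{j-1}$ nodes of the first kind and fewer of the second. So there are at most $2|T|/m_{j-1}$ chains.

For the top node $v$ of a chain, let $q(v)$ be the number of chains in $T_v$, and put
$$\mathrm{len}(v)=2c|T_v|+2g\,q(v).$$
Then $\mathrm{len}(v)\le 2c|T|+2\varepsilon c|T|=c_j|T|$. It suffices to show, bottom-up, that $T_v$ fits into every open subinterval of $J$ of length at least $\mathrm{len}(v)$.

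Let the chain be $v=v_1,\dots,v_p$. Reserve length $c|T_w|$ for each small child $w$ of $v_p$, and length $\mathrm{len}(w)$ for each big child. Let $W$ be the total. For $i<p$, let $x_i$ be the total size of the subtrees rooted at small children of $v_i$.

Take $\rho_p$ to be the least multiple of $u$ greater than $W/2$. For $i<p$, take $\rho_i$ to be the least multiple of $u$ greater than $\rho_{i+1}+cx_i$. As $u\le c$,
$$2\rho_1\le W+2c\sum_{i<p}x_i+2cp\le\mathrm{len}(v)-2g.$$
Hence the given open interval contains $[z-\rho_1,z+\rho_1]$ for some multiple $z$ of $g$. Assign $[z-\rho_i,z+\rho_i]\in\mathcal I_j$ to $v_i$.

The subtrees of the children of $v_p$ fit, in order, into $(z-\rho_p,z+\rho_p)$. For $i<p$, the small subtrees of $v_i$ to the left of $v_{i+1}$ fit into $(z-\rho_i,z-\rho_{i+1})$. Those to the right fit into $(z+\rho_{i+1},z+\rho_i)$. ∎

### 3.2 A preliminary bound

The trees of an $n$-node forest can be placed one after another in $(0,N)$, and $N\le 2^{h+1}e\,n$. Fact 3, Lemma 4 and (1) now give the following.

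**Corollary 5.** *For every choice of the parameters,*
$$\mathrm{sp}(n)=O\Big(n\,2^hh\sum_{j=1}^h\frac{m_j}{m_{j-1}u_j}\Big)+O(n\,2^h).$$

For example, take $h=\lceil\sqrt{\log n}\rceil$, $m_j=2^{jh}$ and $u_j=1$. Then $\mathrm{sp}(n)=O(n\log n\cdot4^{\sqrt{\log n}})$. One factor $2^h$ comes from doubling the space on each level, and the other from the number of centres.

## 4 Final construction with growing precision

The second factor can be removed.

**Theorem 6.** $\mathrm{sp}(n)=O(n\log n\cdot2^{\sqrt{2\log n}})$.

*Proof.* On level $j$ every node already owns space $c_{j-1}\ge2^j$. We can therefore require its radius to have $j$ trailing zeroes, by setting $u_j=2^j$. This divides the number of radii by $2^j$ and lets the level span a factor $2^j$ of subtree sizes.

Accordingly, set $m_j=2^{j(j+1)/2}$ and $h=\lceil\sqrt{2\log n}\rceil$. Then $m_h\ge n$, and $m_j/(m_{j-1}u_j)=1$ for every $j$. Corollary 5 gives $\mathrm{sp}(n)=O(n\,2^hh^2)$. ∎

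## 5 Simple extensions

Bannister et al. [5] proved the following: if a permutation of length $M$ contains every 213-avoiding permutation of length $n$, then there is an $n$-universal point set of size at most $M+3$.

**Corollary 7.** *There are $n$-universal point sets of size $O(n\log n\cdot2^{\sqrt{2\log n}})$.*

Labeling a node by the index of its interval gives a labeling scheme.

**Corollary 8.** *Ordered forests on $n$ nodes have labels of $\log n+\sqrt{2\log n}+O(\log\log n)$ bits that determine both ancestry and the left-to-right order.*

Every proper pattern-closed subclass of the 213-avoiding permutations has superpatterns of length $n\log^{O(1)}n$ [5]. Together with Theorem 10 below, this gives:

**Corollary 9.** *The 213-avoiding permutations form an inclusion-minimal pattern-closed class with no superpatterns of length $n\log^{O(1)}n$.*

## 6 Lower bound of $n\cdot2^{\Omega(\sqrt{\log n})}$

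This section proves the following theorem. No attempt is made to optimize the constants.

**Theorem 10.** *There is $c>0$ such that $\mathrm{sp}(n)\ge n\cdot2^{c\sqrt{\log n}}$ for all large $n$.*

Fix $\delta=10^{-24}$. A word over $\{L,R\}$ describes a lattice path starting at $(0,0)$, where $L$ is the step $(1,0)$ and $R$ is the step $(0,1)$.

A set $H\subseteq\mathbb Z^2$ *follows* a word $\sigma$ of length $K$ if there is a word $\tau$ such that:

- $\sigma$ is a subsequence of $\tau$, and $|\tau|\le(1+\delta)K$;
- at most $\delta K$ vertices of the path of $\tau$ lie outside $H$.

**Lemma 11.** *Let $k$ be a sufficiently large integer and $K=128^{3k}$. Given at most $2^{K^{1/4}}$ subsets of $\mathbb Z^2$, each of size at most $2^{\delta k}K$, there is a word of length $K$ that none of them follows.*

We first deduce the theorem, and then prove the lemma in Sections 6.2 and 6.3.

### 6.1 Building a hard tree

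Let $P$ be a shortest superpattern. It contains the pattern of every forest with at most $n$ nodes, and $|P|\le n^2$. Put $k=\lceil\sqrt{\log n}\rceil$, $K=128^{3k}$ and $\theta=\delta/100$.

A *box* is the intersection of $P$ with an axis-parallel rectangle. There are at most $n^8\le2^{K^{1/4}}$ nonempty boxes. For a tree $T$ with $|T|\le n$, let $f(T)$ be the minimum size of a box containing a copy of $T$. Put $\phi(T)=f(T)/|T|\ge1$.

The forest consisting of $\lfloor n/|T|\rfloor$ copies of $T$ occurs in $P$, and its trees have disjoint bounding rectangles. Therefore
$$|P|\ge n\,\phi(T)/2.\tag{2}$$

**Lemma 12.** *Let $n$ be large. Suppose that $1/\theta\le|T|\le n/(2K)$ and $\phi(T)\le2^{\delta k/2}$. Then there is a tree $T'$ with $|T|\le|T'|\le2K|T|$ and $\phi(T')\ge(1+\delta/5)\phi(T)$.*

*Proof.* Write $f=f(T)$ and $a=\lceil\theta|T|\rceil\le2\theta|T|$.

**The trees.** For $\sigma\in\{L,R\}^K$, build $T_\sigma$ as follows. Take a downward path, the *spine*, consisting of blocks $C_0,\dots,C_K$ of $a$ nodes each. For $1\le i\le K$, attach a copy of $T$ below the last node of $C_{i-1}$. It goes to the left of the spine if $\sigma_i=L$, and to the right otherwise. Then
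$$|T_\sigma|\le(1+\delta/25)K|T|.$$

**Choosing the word.** Consider a box $B$ with $|B|\le(1+\delta/4)Kf$. For a point of $B$, let $x$ and $y$ be its horizontal and vertical ranks within $B$. Call $(\lfloor x/f\rfloor,\lfloor y/f\rfloor)$ its *cell*. Let $H_B$ be the set of cells containing at least $a$ points of $B$. Then
$$|H_B|\le\frac{|B|}a\le\frac{2K\phi(T)}\theta\le2^{\delta k}K.$$
By Lemma 11, some $\sigma$ is followed by none of the sets $H_B$. Put $T'=T_\sigma$.

**No small box contains $T'$.** Suppose that one of these boxes $B$ contains a copy of $T'$. Each attached copy of $T$ has at least $f$ points of $B$ in its bounding rectangle. So it spans at least $f$ ranks in each direction.

Both coordinates increase along the spine. If $\sigma_i=L$, the $i$-th copy lies horizontally between $C_{i-1}$ and $C_i$, so the first coordinate of the cell increases there by at least one. If $\sigma_i=R$, the same holds for the second coordinate.

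Take a monotone lattice path from $(0,0)$ through the cells of all spine nodes, ending at the last one. Let $\tau$ be its word. Between $C_{i-1}$ and $C_i$ select one step equal to $\sigma_i$. The selected steps show that $\sigma$ is a subsequence of $\tau$.

Let $K_L$ and $K_R$ count the letters of $\sigma$. All right copies come after the whole spine in preorder, and they occupy disjoint horizontal ranges. So the last spine node has
$$x\le|B|-K_Rf\le(K_L+\delta K/4)f.$$
Symmetrically, it has $y\le(K_R+\delta K/4)f$. Hence $\tau$ has at most $\delta K/2$ unselected steps.

A block that meets more than one cell accounts for an unselected step of its own. Thus at least $K+1-\delta K/2$ blocks lie in a single cell each. These cells are distinct and belong to $H_B$. The path has at most $K+1+\delta K/2$ vertices, so $H_B$ follows $\sigma$, a contradiction.

It follows that $f(T')>(1+\delta/4)Kf$. Finally, $(1+\delta/4)/(1+\delta/25)\ge1+\delta/5$. ∎

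*Proof of Theorem 10.* Start with a path on $\lceil1/\theta\rceil$ nodes and apply Lemma 12 repeatedly. Each application multiplies the size by at most $2^{22k}$. So for large $n$ the size condition permits at least $\sqrt{\log n}/30$ applications. We reach a tree $T$ with
$$\phi(T)\ge\min\big\{2^{\delta k/2},\,(1+\delta/5)^{\sqrt{\log n}/30}\big\},$$
and (2) completes the proof. ∎

### 6.2 A word that bends at every scale

We turn to Lemma 11. Put $\eta=1/(10\sqrt k)$ and, for every integer $j$,
$$b_j=128^j,\qquad d_j=b_j/4,\qquad r_j=\eta d_j/10.$$
The $k$ integers $j$ with $k<j\le2k$ are called *scales*. For each scale $j$, cut $[0,K]$ into $q_j=K/b_j\ge K^{1/3}$ intervals of length $b_j$, the *$j$-intervals*. Give every such interval $I$ an independent uniform sign $\xi_I\in\{-1,1\}$.

**The curve.** Start with $\gamma_{2k+1}=0$, and define $\gamma_j$ for $j=2k,\dots,k+1$ in turn. The function $\gamma_{j+1}$ is linear on each $j$-interval $I$. Call $I$ *active* if the slope there has absolute value at most $1-\eta$. To obtain $\gamma_j$, add on every active interval $I$, with midpoint $m$, the function
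$$\xi_I\,\eta\,(b_j/2-|x-m|).$$
All slopes stay in $[-1,1]$.

The added slope has mean zero on $I$, where the old slope is constant. So each scale increases the mean squared slope by at most $\eta^2$, and this mean never exceeds $1/100$. By Markov's inequality, for every choice of signs,
$$\text{at most } q_j/50\text{ of the $j$-intervals are inactive.}\tag{3}$$

**The word.** Set $S(0)=0$. If $S(i-1)\le\gamma_{k+1}(i)$, let $\sigma_i=L$ and $S(i)=S(i-1)+1$. Otherwise let $\sigma_i=R$ and $S(i)=S(i-1)-1$. By induction, $|S(i)-\gamma_{k+1}(i)|\le1$. Adding up the heights of the finer bends gives, for every scale $j$ and large $k$,
$$|S(i)-\gamma_j(i)|\le1+\eta b_j/254\le r_j/4.\tag{4}$$

We measure bends by second differences,
$$\Delta_dF(t)=F(t+d)-2F(t)+F(t-d).$$

**Fact 13.** *If $F:\mathbb Z\to\mathbb R$ has finitely many nonzero increments, then*
$$\sum_{d=1,2,4,\dots}\ \sum_t\frac{(\Delta_dF(t))^2}{d^2}\le4\sum_t\big(F(t+1)-F(t)\big)^2.$$

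*Proof.* Let $A_d(t)=(F(t+d)-F(t))/d$. Then $A_{2d}(t)=(A_d(t)+A_d(t+d))/2$. Squaring and summing gives
$$\sum_tA_d(t)^2-\sum_tA_{2d}(t)^2=\frac14\sum_t\frac{(\Delta_dF(t))^2}{d^2}.$$
The sum over $d$ telescopes. ∎

### 6.3 Compressing the signs

Suppose that a set $H$ with $|H|\le2^{\delta k}K$ follows $\sigma$. Let $\tau$ be a witness, of length $K'\le(1+\delta)K$. We will give a short description of most of the signs at one scale.

Fix an occurrence of $\sigma$ in $\tau$, and call the other letters *inserted*. Give $L$ the value $+1$ and $R$ the value $-1$. Among the first $t$ letters of $\tau$, let:

- $Z(t)$ be the sum of all values;
- $U(t)$ be the number of inserted letters;
- $W(t)$ be the sum of the values of the inserted letters.

Extend these functions as constants to the left of $0$ and to the right of $K'$. With $i(t)=t-U(t)$, we have
$$Z(t)=S(i(t))+W(t)\qquad(0\le t\le K').\tag{5}$$
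Let $H_t=\{X-Y:(X,Y)\in H,\ X+Y=t\}$. The path of $\tau$ is in $H$ at time $t$ exactly when $Z(t)\in H_t$.

**Choosing a scale.** Put $D=2^{\delta k}/\delta$ and $M=2^{41}$, so that $2Mr_j=r_{j+6}$. An integer time $t\in[0,K']$ is *regular* for the scale $j$ if all of the following hold, with $d=d_j$ and $r=r_j$.

- **(a)** $Z(t)\in H_t$ and $|H_t|\le D$.
- **(b)** More than half of the elements of $H_t$ within distance $2Mr$ of $Z(t)$ are within distance $r$ of it.
- **(c)** $|\Delta_dU(t)|\le r$ and $|\Delta_dW(t)|\le r$.
- **(d)** $U(t+d)-U(t-d)\le d/10$.

**Claim 14.** *At most $10^5\delta kK$ pairs $(t,j)$ are irregular.*

*Proof.* Condition (a) fails for at most $\delta K+|H|/D\le2\delta K$ times, hence for at most $2\delta kK$ pairs.

Fix a time satisfying (a). The number of elements of $H_t$ within distance $r_j$ of $Z(t)$ is nondecreasing in $j$ and lies between $1$ and $D$. If (b) fails at $j$, this number at least doubles between $j$ and $j+6$. This happens for at most $6\log D\le12\delta k$ scales. There are at most $2K$ times, so we get at most $24\delta kK$ pairs.

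The squared increments of $U$ sum to at most $\delta K$, and so do those of $W$. Also $r_j^2/d_j^2=1/(10^4k)$. By Fact 13, condition (c) fails for at most $8\cdot10^4\delta kK$ pairs.

Finally, $\sum_t(U(t+d)-U(t-d))\le2d\delta K$. So (d) fails for at most $20\delta kK$ pairs. ∎

Choose a scale $j$ uniformly, and then an offset $t_0\in\{0,\dots,d_j-1\}$ uniformly. Write $d,r,q$ for $d_j,r_j,q_j$, and note that $dq=K/4$. Let $t_\ell=t_0+\ell d$ for $\ell\in\mathbb Z$. The times $t_\ell\in[0,K']$ are the *samples*, and there are at most $5q$ of them.

By Claim 14, the number of irregular samples divided by $q$ has expectation at most $4\cdot10^5\delta$. By Fact 13 applied to $Z$, the quantity $\sum_\ell(\Delta_dZ(t_\ell))^2/(r^2q)$ has expectation at most
$$\frac1k\cdot\frac4K\cdot10^4k\cdot8K=3.2\cdot10^5.$$
By Markov's inequality, we can fix $j$ and $t_0$ such that
$$\#\{\text{irregular samples}\}\le2\cdot10^6\delta q,\qquad\sum_\ell(\Delta_dZ(t_\ell))^2\le10^6r^2q.\tag{6}$$

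**Recovering the path.** We compute approximations $\hat z_\ell$ with $|\hat z_\ell-Z(t_\ell)|\le r$ for all samples, beginning with $\hat z_{-2}=\hat z_{-1}=0$. For each sample in turn:

1. Compute the prediction $p_\ell=2\hat z_{\ell-1}-\hat z_{\ell-2}$.
2. Let $y_\ell$ be the lower median of $H_{t_\ell}\cap[p_\ell-Mr,p_\ell+Mr]$, or $p_\ell$ if this set is empty.
3. Put $\hat z_\ell=y_\ell+e_\ell r$, where the *correction* $e_\ell$ is the integer of least absolute value giving $|\hat z_\ell-Z(t_\ell)|\le r$.

The approximations are determined by $H$, $j$, $t_0$ and the corrections.

**Claim 15.** $\sum_\ell|e_\ell|\le q/1000$.

*Proof.* Let $\Delta=|\Delta_dZ(t_{\ell-1})|$. Then $|p_\ell-Z(t_\ell)|\le\Delta+3r$, so $|e_\ell|\le M+3+\Delta/r$.

If $\Delta>Mr/2$, this gives $|e_\ell|\le5\Delta/r\le10\Delta^2/(Mr^2)$.

If $\Delta\le Mr/2$, it gives $|e_\ell|\le2M$. In this case the window in step 2 contains $[Z(t_\ell)-r,Z(t_\ell)+r]$ and lies within distance $2Mr$ of $Z(t_\ell)$. If $t_\ell$ is also regular, then (b) places the median within $r$ of $Z(t_\ell)$, so $e_\ell=0$.

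By (6), the total is at most $10^7q/M+4\cdot10^6M\delta q\le q/1000$. ∎

**Locating the bends.** The $s$-th $j$-interval has midpoint $\mu_s=(4s-2)d$, for $1\le s\le q$. Let $\ell(s)$ be the index of the first sample with $i(t_\ell)\ge\mu_s-d/2$.

The value $i(t_\ell)$ grows by at most $d$ from one sample to the next. It starts below $d$ and ends above $K-d$. Therefore $\ell(s)$ exists, and
$$|i(t_{\ell(s)})-\mu_s|\le d/2,\qquad\ell(s+1)\ge\ell(s)+4.$$
Both $t_{\ell(s)}-d$ and $t_{\ell(s)}+d$ are samples, since $t\ge i(t)$ and $K'-t\ge K-i(t)$.

We describe these indices by the $q$ nonnegative integers $\ell(1)$ and $\ell(s+1)-\ell(s)-4$. As $\ell(q)d\le\mu_q+d/2+\delta K$, their sum is
$$\ell(q)-4(q-1)\le4\delta q+3\le q/1000.\tag{7}$$

**Claim 16.** *Let $I$ be the $s$-th $j$-interval and let $\ell=\ell(s)$. If $I$ is active and $t_\ell$ is regular, then $\hat z_{\ell+1}-2\hat z_\ell+\hat z_{\ell-1}$ has sign $-\xi_I$.*

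*Proof.* Write $t=t_\ell$, $i=i(t)$, $d_+=i(t+d)-i$ and $d_-=i-i(t-d)$. By (c), $|d_+-d_-|\le r$. By (d), $0.9d\le d_-\le d$. Equation (5) gives
$$\Delta_dZ(t)=S(i+d_+)-2S(i)+S(i-d_-)+\Delta_dW(t).$$
We make three changes to the right-hand side, each of which alters it by at most $r$:

- drop $\Delta_dW(t)$, using (c);
- replace $d_+$ by $d_-$, using that $S$ is 1-Lipschitz;
- replace $S$ by $\gamma_j$, using (4).

The points $i\pm d_-$ lie in $I$, where $\gamma_{j+1}$ is linear. So what remains is
$$\Delta_{d_-}\gamma_j(i)=-2\xi_I\,\eta\,(d_--|i-\mu_s|).$$
Its absolute value is at least $0.8\eta d=8r$. Thus $\Delta_dZ(t)$ has sign $-\xi_I$ and absolute value at least $5r$. Passing to the approximations changes it by at most $4r$. ∎

*Proof of Lemma 11.* Fix one of the given sets $H$ and a scale $j$. A *description* consists of an offset $t_0$ and a vector of $6q$ integers: the corrections, padded with zeroes to length $5q$, and the $q$ integers locating the bends. By Claim 15 and (7), we need only vectors whose absolute values sum to at most $x=\lfloor q/500\rfloor$. The number of descriptions is therefore at most
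$$K\cdot2^x\binom{6q+x}{x}\le K\cdot2^{q/10}.$$

Each description determines a guess for the $q$ signs at scale $j$, by the rule in Claim 16. If $H$ follows $\sigma$, then by (3), (6) and Claim 16 there are a scale and a description whose guess has at most $q/10$ errors.

A fixed guess is that accurate for at most $2^{0.47q}$ of the $2^q$ equally likely sign vectors. Since $q\ge K^{1/3}$, the probability that some given set follows $\sigma$ is at most
$$2^{K^{1/4}}\cdot k\cdot K\cdot2^{-0.43K^{1/3}}.$$
This is less than 1 for large $k$. ∎

## 7 Conclusions

The shortest superpattern for the 213-avoiding permutations has length $n\cdot2^{\Theta(\sqrt{\log n})}$, and the lower bound needs only the patterns of forests in which every node has at most two children. We have not determined the constant in the exponent. The construction gives $\sqrt2$, while the lower bound gives a very small constant.

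Theorem 10 limits the reduction of [5], but it is not a lower bound for universal point sets. Whether $n\log^{O(1)}n$ points suffice for planar graphs is not decided here. It would also be interesting to know whether the term $\sqrt{\log n}$ in Corollary 8 is necessary for arbitrary decoders, since ancestry alone needs only $O(\log\log n)$ additional bits.
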